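\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,esint}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\bv}{\bar v}
\newcommand{\bw}{\bar w}
\newcommand{\Wrel}{W_{\mathrm{rel}}}
\newcommand{\la}{\lambda}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cof}{cof}

\begin{document}

\title[Sharp asymptotics for a wrinkled sheet on a sphere]{Sharp energy asymptotics for the wrinkling of a thin circular sheet on a spherical substrate}
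\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A thin elastic disk that is made to conform to a compliant sphere develops radial wrinkles.
In the F\"oppl--von K\'arm\'an model with a Winkler substrate studied by Bella and Kohn, the
minimum energy at thickness $h$ exceeds its limit as $h\to0$ by an amount known to lie between
$ch$ and $Ch|\log h|^C$. We prove that this excess energy equals
$\gamma_1h-\gamma_2h^{3/2}+o(h^{3/2})$, with explicit positive constants $\gamma_1$ and
$\gamma_2$. The first term is the cost of changing the number of wrinkles with the radius, and
the second is a gain at the free edge. We also describe the deformations whose energy is within
$O(h^{3/2})$ of the minimum. Their wrinkles gather into well-separated bundles, each with a
Gaussian amplitude profile of explicit width. In particular, the wrinkles concentrate on a
vanishing fraction of the sheet, and their slopes cannot remain bounded.
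\end{abstract}

\maketitle

\section{Introduction}

We study a flat elastic disk of thickness $h$ that is bonded to a compliant sphere, but free to
slide along it. The outer circles of the disk are too long for the sphere, and they dispose of
their excess length by wrinkling. The bending resistance and the substrate together select a
wavelength of order $h$, the same at every radius. The tension in the sheet selects a direction:
the wrinkles should run along rays. These two preferences conflict, because rays are not
parallel. Our aim is to compute the price of this conflict, and to find out how the sheet
resolves it.

Wrinkling caused by geometric incompatibility has been studied from several points of view. We
mention \cite{HD,DSG} for sheets on spheres, and \cite{Tobasco} for the leading-order energy of
general shallow shells. The conflict between spacing and direction is central to
\cite{Aharoni}, where wrinkle patterns are compared with smectics, and to \cite{Tovkach}. The
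latter paper derives, formally, a Ginzburg--Landau functional for the amplitude of radial
wrinkles. It also reports patterns in which domains of evenly spaced wrinkles are separated by
defect-rich zones.

The closest earlier work is that of Bella and Kohn \cite{BK}, whose model we use. They showed
that the minimum energy converges to the minimum of a one-dimensional \emph{effective
functional}, and that the difference $\epsilon$, called the \emph{excess energy}, satisfies
\[
 ch\le\epsilon\le h\exp\bigl(C|\log h|^{1/2}\log|\log h|\bigr).
\]
Bella and Rom\'an \cite{BR} improved the upper bound to $Ch|\log h|^C$. (They also treated
softer substrates, which we do not consider.) As far as we know these are the best available
bounds, so the scaling law of $\epsilon$ has remained open. For some wrinkling problems without
a substrate, the prefactor of the excess energy has been characterized as the minimum of a
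limiting variational problem \cite{Bella,BM,Marziani}.

Our main result, Theorem~\ref{thm1}, is the expansion
\[
 \epsilon=\gamma_1h-\gamma_2h^{3/2}+o(h^{3/2}),
\]
with both constants in closed form. Thus the logarithm is absent, and we obtain the prefactor as
well as the following term. The constant $\gamma_1$ comes from a family of harmonic oscillators,
one for each angular Fourier mode. The constant $\gamma_2$ comes from a layer of width $h^{1/2}$
at the free edge.

The second constant is not obtained by treating the Fourier modes separately. To find it we need
to know what the pattern looks like, and this is the content of Theorem~\ref{thm2}. The wrinkles
of a nearly optimal deformation do not fill the wrinkled annulus. They form bundles of angular
width of order $h^{1/2}$, separated by much wider gaps, and across each bundle the amplitude is
a Gaussian.

Several of our tools are borrowed. The effective functional, the Fourier decomposition in the
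angle, and the role of the length $h^{1/2}$ are from \cite{BK}. The use of an equilibrated
stress to bound the energy from below is a standard duality argument; compare \cite{Tobasco}.
Harmonic approximation and the IMS localization formula come from semiclassical analysis
\cite{Simon}. Our amplitude is governed by a magnetic Laplacian, in line with the analogy with
superconductors drawn in \cite{Tovkach}. For that operator, the description of ground states by
holomorphic functions and the lowering of the energy at a boundary are classical; see
\cite{ABN,FH}. The additional ingredient here is the membrane energy, which forces the amplitude
to be locally constant along rays.

Section~\ref{sec:model} recalls the model and states the two theorems. Section~\ref{sec:lb}
proves the lower bound in Theorem~\ref{thm1}, using a description of the amplitude that is stated
there as Proposition~\ref{prop}. Section~\ref{sec:prop} proves this proposition and deduces
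Theorem~\ref{thm2}. The matching upper bound is proved in Section~\ref{sec:ub} by an explicit
construction.

\section{The model and the main results}\label{sec:model}

Let $\Omega\subset\R^2$ be the disk of radius $r_0$ about the origin, $R$ the radius of the
sphere, and $\alpha_s>0$ the relative stiffness of the substrate. For an in-plane displacement
$u\in H^1(\Omega;\R^2)$ and an out-of-plane displacement $\xi\in H^2(\Omega)$, the energy of
\cite{BK} is
\begin{equation}\label{energy}
 E_h(u,\xi):=\int_\Omega\Bigl|e(u)+\frac12\nabla\xi\otimes\nabla\xi\Bigr|^2
 +h^2|\nabla^2\xi|^2+\frac{\alpha_s}{h^2}\Bigl|\xi+\frac{|x|^2}{2R}\Bigr|^2\ud x,
\end{equation}
where $e(u)$ is the symmetric part of $\nabla u$. We use polar coordinates $(r,\theta)$ and write
\[
 a:=\alpha_s^{1/2},\qquad \la:=\alpha_s^{-1/4}h,\qquad w:=\xi+\frac{|x|^2}{2R}.
\]
Thus $w$ is the height of the sheet above the sphere, and $2\pi\la$ is the preferred wavelength.

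The effective functional, defined on functions with $\bv(0)=0$, is
\[
 F_0(\bv):=\int_0^{r_0}\Bigl[\Bigl(\bv'+\frac{r^2}{2R^2}\Bigr)^2
 +\Wrel\Bigl(\frac{\bv}{r}\Bigr)\Bigr]r\ud r,\qquad
 \Wrel(\eta):=\begin{cases}\eta^2,&\eta\ge-2a,\\-4a(a+\eta),&\eta\le-2a.\end{cases}
\]
As in \cite{BK} we assume $\alpha_s<2^{-8}(r_0/R)^4$, which says that
$r_w:=(16ar_0R^2)^{1/3}$ is less than $r_0$. The minimizer of $F_0$ is then \cite[Section~2]{BK}
\begin{equation}\label{v0}
 \bv_0(r)=\begin{cases}-2ar+\dfrac{3r(r_w^2-r^2)}{16R^2},&r\le r_w,\\[2mm]
 -2ar-r\,m(r),&r\ge r_w,\end{cases}
\end{equation}
where
\begin{equation}\label{m}
 m(r):=\frac1r\Bigl(\frac{r^3-r_w^3}{6R^2}-2ar_0\log\frac r{r_w}\Bigr)\quad\text{for }r\ge r_w,
 \qquad m(r):=0\quad\text{for }r\le r_w.
\end{equation}
The number $m(r)$ is the fraction of its length that the circle of radius $r$ must store in
wrinkles. On $[r_w,r_0]$ we have $(rm)'=(4r^3-r_w^3)/(8R^2r)>0$, so $m(r)/(r-r_w)$ is smooth and
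positive there.

Here is our main result.

\begin{theorem}\label{thm1}
Let $0<\alpha_s<2^{-8}(r_0/R)^4$. As $h\to0$, the excess energy
$\epsilon:=\inf E_h-2\pi\min F_0$ satisfies
\[
 \epsilon=\gamma_1h-\gamma_2h^{3/2}+o(h^{3/2}),
\]
where
\[
 \gamma_1:=8\pi\sqrt{2r_0}\,\alpha_s^{1/4}\int_{r_w}^{r_0}\frac{m(r)}{\sqrt r}\ud r,
 \qquad
 \gamma_2:=2^{7/4}\pi\sqrt{r_0}\,\alpha_s^{1/8}\,m(r_0).
\]
\end{theorem}

The integral is elementary: with $\nu:=r_0/r_w$,
\[
 \gamma_1=128\sqrt2\,\pi\,\alpha_s^{3/4}r_0
 \Bigl(\frac{\nu^3}{15}-\frac{9\sqrt\nu}{10}+\frac56+\frac{\log\nu}{4}\Bigr).
\]
The factor $2\pi$ in the definition of $\epsilon$ is a matter of normalization, since the
computations in \cite{BK,BR} average over $\theta$. Those papers also omit lower-order terms from
the polar form of $\nabla^2\xi$. We keep the full Hessian, but Theorem~\ref{thm1} holds for
either version (Remark~\ref{rem}).

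To describe the pattern, we expand $w=\sum_{n\in\Z}w_n(r)e^{in\theta}$ and set
$w^+:=\sum_{n>0}w_ne^{in\theta}$. Since $w=w_0+2\re w^+$, we may regard $2|w^+|$ as the local
amplitude of the wrinkles. The relevant angular and radial scales are
\begin{equation}\label{scales}
 \tau(r):=\la^{1/2}\Bigl(\frac{2}{r_0r}\Bigr)^{1/4},\qquad \ell(r):=\frac{\la}{\tau(r)}.
\end{equation}
Both are of order $h^{1/2}$. Distances between angles are measured on the circle.

\begin{theorem}\label{thm2}
Let $\alpha_s$ be as in Theorem~\ref{thm1}, and suppose that
$E_h(u_h,\xi_h)\le\inf E_h+C_0h^{3/2}$ for a fixed $C_0$. Then $w=\xi_h+|x|^2/2R$ has the
following properties as $h\to0$.
\begin{enumerate}[(i)]
\item For each $r_1\in(r_w,r_0]$ there are finitely many angles $\theta_j$ and weights $c_j>0$,
depending on $h$, such that $h^{-1/2}\min_{i\ne j}|\theta_i-\theta_j|\to\infty$ and, for every
$T>0$,
\[
 h^{-1/2}\int_{r_1-T\sqrt h}^{r_1}\int_0^{2\pi}
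 \Bigl|\,\frac{|w^+|^2}{h^2}-\sum_jc_j\,e^{-|\theta-\theta_j|^2/\tau(r_1)^2}\Bigr|
 \ud\theta\ud r\to0.
\]
\item We have $\int_\Omega|\nabla w|^2\ud x\to2\int_\Omega m\ud x>0$, whereas
$\|\nabla w\|_{L^p(\Omega)}$ tends to $0$ for $1\le p<2$ and to $\infty$ for $2<p\le\infty$.
\end{enumerate}
\end{theorem}

Bella and Kohn remarked that the slopes in their construction are not bounded uniformly in $h$.
By part (ii), minimizers share this feature. This is a statement about the model \eqref{energy},
which is itself a small-slope approximation. The required growth is slow: the deformations of
Section~\ref{sec:ub} have slopes $O(|\log h|^{1/2})$.

Let us explain informally where the constants come from. The mode $e^{in\theta}$ has the
preferred wavelength only at the radius $r=\la n$. Near this radius its excess energy is
proportional to
\[
 \int|w_n'|^2+\ell^{-4}(r-\la n)^2|w_n|^2\ud r\ \ge\ \ell^{-2}\int|w_n|^2\ud r.
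\]
Summing over $n$, and using that the modes together store the length fraction $m$, we arrive at
$\gamma_1h$. Near equality forces $w^+$ to be close to a holomorphic function, after rescaling
and removal of a Gaussian weight and a phase. The membrane energy forces $|w^+|$ to be nearly
independent of $r$ on the scale $\ell$. Only a Gaussian profile in $\theta$ meets both demands.
At the free edge the amplitude is still locked in this way, but the phase can relax. The
resulting gain is $\gamma_2h^{3/2}$.

\section{The lower bound}\label{sec:lb}

From now on $h$ is small, and $X\lesssim Y$ means $X\le CY$ with $C$ depending only on
$\alpha_s,r_0,R$ (and on $C_0$, where it appears). We write $\|\cdot\|$ for the norm of
$L^2(\Omega)$. The subscripts $r$ and $\theta$ denote polar components, not derivatives.

We begin with an exact formula for the excess energy of a deformation,
\[
 \cE:=E_h(u,\xi)-2\pi F_0(\bv_0).
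\]
The limiting stress is $\sigma:=\sigma_re_r\otimes e_r+\sigma_\theta e_\theta\otimes e_\theta$,
where $\sigma_r:=\bv_0'+r^2/2R^2$ and $\sigma_\theta:=\bv_0/r+m$. By \eqref{v0},
\begin{equation}\label{stress}
 (\sigma_r+2a,\ \sigma_\theta+2a)=
 \begin{cases}\dfrac{1}{16R^2}\bigl(3r_w^2-r^2,\ 3r_w^2-3r^2\bigr),&r\le r_w,\\[2mm]
 (2ar_0/r,\ 0),&r\ge r_w.\end{cases}
\end{equation}
In particular $\sigma_r$ is of class $C^{1,1}$ and positive on $[0,r_0)$. Since
$(r\sigma_r)'=\sigma_\theta$ and $\sigma_r(r_0)=0$, we have $\int_\Omega\sigma:e(v)\ud x=0$ for
all $v\in H^1(\Omega;\R^2)$. Moreover $2\pi F_0(\bv_0)=\int_\Omega(|\sigma|^2+4am)\ud x$.

Define $v$ by $u=\bv_0e_r+wx/R+v$. Then $e(u)+\frac12\nabla\xi\otimes\nabla\xi=\sigma+Z$, where
\begin{equation}\label{Z}
 Z:=e(v)+\frac12\nabla w\otimes\nabla w+\frac wR\,\mathrm{Id}-m\,e_\theta\otimes e_\theta.
\end{equation}
Expanding the squares in \eqref{energy}, we obtain
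\begin{equation}\label{split}
 \cE=\|Z\|^2+Q(w)+\cL(w),
\end{equation}
with
\begin{align*}
 Q(w)&:=\int_\Omega a\la^2|\nabla^2w|^2+\sigma\nabla w\cdot\nabla w+a\la^{-2}w^2\ud x,\\
 \cL(w)&:=\frac2R\int_\Omega w\tr\sigma-a\la^2\Delta w+\frac{a\la^2}{R}\ud x.
\end{align*}
The polar components of $H:=\nabla^2w$ are $H_{rr}=\partial_{rr}w$,
$H_{r\theta}=\partial_r(\partial_\theta w/r)$ and
$H_{\theta\theta}=\partial_{\theta\theta}w/r^2+\partial_rw/r$. Integration by parts in $\theta$
gives $-\int_\Omega(\partial_\theta w/r)^2\ud x=\int_\Omega w(H_{\theta\theta}-\partial_rw/r)\ud x$.
Hence, if $w(0)=0$,
\begin{equation}\label{QP}
 Q(w)=P(w)-a\int_0^{2\pi}w(r_0,\theta)^2\ud\theta,
\end{equation}
where every term of
\[
 P(w):=\int_\Omega a\Bigl(\la H_{\theta\theta}+\frac w\la\Bigr)^2
 +a\la^2\bigl(H_{rr}^2+2H_{r\theta}^2\bigr)+\sigma_r(\partial_rw)^2
 +(\sigma_\theta+2a)\frac{(\partial_\theta w)^2}{r^2}\ud x
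\]
is nonnegative.

We now pass to Fourier modes on the interval $J:=(r_w/2,r_0)$. Let
\[
 \kappa_n:=\frac{\la|n|}{r},\qquad p_n:=\sigma_r+2a\kappa_n^2,\qquad
 V_n:=\frac{\sqrt a}{\la}(1-\kappa_n^2),
\]
and define
\[
 q_n(f):=\int_J\bigl(p_n|f'|^2+V_n^2|f|^2\bigr)r\ud r,\qquad
 \rho(r):=\fint_0^{2\pi}\frac{(\partial_\theta w)^2}{2r^2}\ud\theta
 =\la^{-2}\sum_{n>0}\kappa_n^2|w_n|^2.
\]
The relevant modes belong to $\cN:=\{n\in\Z:r_w/4\le\la n\le2r_0\}$. For $n\in\cN$, the functions
$\kappa_n$ and $p_n$ are bounded above and below on $J$ by positive constants. For all other
$n\ge0$ we have $\kappa_n\le1/2$ on $J$ or $\kappa_n\ge2$ on $J$.

\begin{lemma}\label{lm1}
Suppose that $\cE\le2\gamma_1h$. Then
\begin{gather}
 \|Z\|^2+\int_{\{r<r_w/2\}}|\nabla w|^2\ud x
 +\sum_{n\in\Z}\int_J(1+\kappa_n^2)|w_n'|^2+V_n^2|w_n|^2\ud r\lesssim\la,\label{a1}\\
 \|\rho-m\|_{L^2(J)}\lesssim\|Z\|+\la,\label{a2}\\
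 \sum_{n\in\Z}\int_I(1+\kappa_n^2)|w_n|^2\ud r\lesssim\la^2|I|
 \quad\text{for all intervals $I\subset J$ with $|I|\ge\la$},\label{a3}\\
 \cE\ge\|Z\|^2+4\pi\sum_{n\in\cN}q_n(w_n)-C\la^{7/4}.\label{a4}
\end{gather}
\end{lemma}

\begin{proof}
Let $\bw:=w_0$ and $\tilde w:=w-\bw$, so that $\tilde w(0)=0$. By rotational invariance,
$Q(w)=Q(\bw)+Q(\tilde w)$ and $\cL(w)=\cL(\bw)$. As $\sigma_r\ge0$, we have
$Q(\bw)\ge a\la^2\|\nabla^2\bw\|^2+a\la^{-2}\|\bw\|^2$, and so
$|\cL(\bw)|\le\frac12Q(\bw)+C\la^2$. Thus
\begin{equation}\label{start}
 \cE\ge\|Z\|^2+\frac12Q(\bw)+P(\tilde w)-a\int_0^{2\pi}\tilde w(r_0,\theta)^2\ud\theta-C\la^2.
\end{equation}
The bound $E_h\lesssim1$ gives $\|w\|\lesssim\la$ and $\|\nabla^2w\|\lesssim\la^{-1}$, hence
$\|\nabla w\|\lesssim1$. By the trace inequality, the boundary term in \eqref{start} is at most
$C\|w\|\|w\|_{H^1}\lesssim\la$. Therefore
\begin{equation}\label{Pbound}
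 \|Z\|^2+Q(\bw)+P(\tilde w)\lesssim\la.
\end{equation}
In view of \eqref{stress}, this bounds the first two terms of \eqref{a1}. By Plancherel's
formula,
\begin{equation}\label{Pmodes}
 P(\tilde w)\ge2\pi\sum_{n\ne0}\int_J\Bigl[\Bigl|V_nw_n+\sqrt a\,\la\frac{w_n'}{r}\Bigr|^2
 +2a\kappa_n^2\Bigl|w_n'-\frac{w_n}r\Bigr|^2+a\la^2|w_n''|^2+\sigma_r|w_n'|^2\Bigr]r\ud r.
\end{equation}
Since $\sum_n\int_J(\la^2|w_n'|^2+\kappa_n^2|w_n|^2)\ud r\lesssim\la^2\|\nabla w\|^2\lesssim\la^2$,
it follows that
\[
 \sum_{n\in\Z}\int_JV_n^2|w_n|^2+\kappa_n^2|w_n'|^2+\la^2|w_n''|^2\ud r\lesssim\la,
\]
where the term $n=0$ is controlled by $Q(\bw)$. If $\la|n|\ge r_w/4$, then
$|w_n'|^2\lesssim\kappa_n^2|w_n'|^2$. Otherwise $V_n^2\gtrsim\la^{-2}$, and we use
$\int_J|w_n'|^2\lesssim\int_J(\la^2|w_n''|^2+\la^{-2}|w_n|^2)$. This proves \eqref{a1}.

Next let $g(r):=\fint v_r\ud\theta$. Averaging \eqref{Z} over $\theta$ gives
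\[
 \fint Z_{rr}\ud\theta=g'+\frac12\fint(\partial_rw)^2\ud\theta+\frac{\bw}R,\qquad
 \fint Z_{\theta\theta}\ud\theta=\frac gr+\rho-m+\frac{\bw}R.
\]
The first identity and \eqref{a1} yield $\|g'\|_{L^1(J)}\lesssim\|Z\|+\la$. On
$J':=(r_w/2,3r_w/4)$ we have $m=0$ and $\sigma_\theta+2a\gtrsim1$, so
$\int_{J'}\rho\ud r\lesssim\la$ by \eqref{Pbound}. The second identity then gives
$\|g\|_{L^1(J')}\lesssim\|Z\|+\la$. Hence $\|g\|_{L^\infty(J)}\lesssim\|Z\|+\la$, and using the
second identity once more we obtain \eqref{a2}.

Since $1\lesssim\kappa_n^2+\la^2V_n^2$, the left side of \eqref{a3} is at most
$C\la^2\int_I\rho\ud r+C\la^3$. By \eqref{a1} and \eqref{a2},
$\int_I\rho\ud r\lesssim|I|+|I|^{1/2}\la^{1/2}$. This proves \eqref{a3}.

We can now improve the boundary estimate. On $I=(r_0-\la^{1/2},r_0)$ we have
$|f(r_0)|^2\le|I|^{-1}\int_I|f|^2+2\int_I|f||f'|$, so \eqref{a1} and \eqref{a3} give
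\begin{equation}\label{trace}
 \sum_{n\in\Z}(1+\kappa_n(r_0)^2)|w_n(r_0)|^2\lesssim\la^2+\la^{5/4}\la^{1/2}\lesssim\la^{7/4}.
\end{equation}
Finally we expand the first two squares in \eqref{Pmodes}. The cross terms of the first are
bounded by $C\la\sum_n\int_J|V_nw_n||w_n'|\ud r\lesssim\la^2$. Those of the second are a positive
multiple of
\[
 -\sum_n\int_J\kappa_n^2(|w_n|^2)'\ud r
 \ge-\sum_n\Bigl(\kappa_n(r_0)^2|w_n(r_0)|^2+\int_J\frac{2\kappa_n^2}{r}|w_n|^2\ud r\Bigr)
 \ge-C\la^{7/4}.
\]
The modes $n$ and $-n$ contribute equally, so \eqref{a4} follows from \eqref{start} and
\eqref{trace}.
\end{proof}

The next lemma is a version of the usual factorization of the harmonic oscillator. Let
\[
 \cD_nf:=\sqrt{p_n}\,f'+V_nf,\qquad \omega:=2\sqrt{a(\sigma_r+2a)}.
\]
On $[r_w,r_0]$ we have $\omega=2\sqrt2\,a\sqrt{r_0/r}$. The constants of Theorem~\ref{thm1} can
therefore be written as
\begin{equation}\label{consts}
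 \gamma_1h=4\pi\la\int_{r_w}^{r_0}\omega m\ud r,\qquad
 \gamma_2h^{3/2}=\frac{\Lambda}{2\sqrt2},\qquad
 \Lambda:=4\pi\la\,\ell(r_0)\,\omega(r_0)\,m(r_0).
\end{equation}

\begin{lemma}\label{lm2}
For $n\in\cN$ and $f\in H^1_0(J;\mathbb C)$,
\[
 \Bigl|q_n(f)-\int_J|\cD_nf|^2r\ud r-\frac1\la\int_J\omega\kappa_n^2|f|^2\ud r\Bigr|
 \le\frac12\int_J|\cD_nf|^2r\ud r+C\int_J|f|^2\ud r.
\]
\end{lemma}

\begin{proof}
Expanding $|\cD_nf|^2$ and integrating by parts, we find
\[
 q_n(f)=\int_J|\cD_nf|^2r\ud r+\int_J(r\sqrt{p_n}\,V_n)'|f|^2\ud r.
\]
Since $rV_n'=2\sqrt a\,\kappa_n^2/\la$ and $p_n-(\sigma_r+2a)=-2a(1-\kappa_n^2)$,
\[
 (r\sqrt{p_n}\,V_n)'=\frac{\omega\kappa_n^2}{\la}+b_nV_n,\qquad
 b_n:=(r\sqrt{p_n})'-\frac{4a\kappa_n^2}{\sqrt{p_n}+\sqrt{\sigma_r+2a}}.
\]
The functions $b_n$ and $\sqrt{p_n}$ are bounded in $W^{1,\infty}(J)$, uniformly in $h$ and
$n\in\cN$. Writing $f^*$ for the complex conjugate, we have
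$V_n|f|^2=\re(f^*\cD_nf)-\frac12\sqrt{p_n}(|f|^2)'$. Hence
\[
 \int_Jb_nV_n|f|^2\ud r=\int_Jb_n\re(f^*\cD_nf)+\frac12(b_n\sqrt{p_n})'|f|^2\ud r,
\]
and Young's inequality completes the proof.
\end{proof}

To apply this lemma we separate the interior from the edge. Fix $T\ge1$ and define, on $J$,
\[
 \chi_0:=\cos\frac{\pi(r-r_w/2)}{r_w}\ \text{ for }r<r_w,\qquad
 \chi_1:=\cos\frac{\pi(r_0-r)}{2T\ell(r_0)}\ \text{ for }r>r_0-T\ell(r_0),
\]
both extended by zero. Let $\chi_2:=(1-\chi_0^2-\chi_1^2)^{1/2}$; this is a Lipschitz function
vanishing at both ends of $J$. The IMS formula is the pointwise identity
\begin{equation}\label{IMS}
 \sum_{i=0}^2|(\chi_if)'|^2=|f'|^2+|f|^2\sum_{i=0}^2(\chi_i')^2.
\end{equation}
Together with \eqref{a3}, it gives
\[
 \sum_{n\in\cN}q_n(w_n)\ge\sum_{n\in\cN}\bigl(q_n(\chi_1w_n)+q_n(\chi_2w_n)\bigr)
 -C\frac{\la^{3/2}}T-C\la^2.
\]
We apply Lemma~\ref{lm2} to $\chi_2w_n$. The modes $n>0$ outside $\cN$ satisfy
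$\kappa_n^2\lesssim\la^2V_n^2$, so by \eqref{a1} they contribute $O(\la)$ to $\int_J\rho\ud r$.
Using \eqref{a2} and $\chi_0m=0$, we obtain
\begin{align*}
 \frac{4\pi}\la\sum_{n\in\cN}\int_J\omega\kappa_n^2|\chi_2w_n|^2\ud r
 &\ge4\pi\la\int_J(1-\chi_1^2)\,\omega m\ud r-C\la(\|Z\|+\la)\\
 &\ge\gamma_1h-\frac{\Lambda T}2-\|Z\|^2-C_T\la^2.
\end{align*}
Here and below, $C_T$ may also depend on $T$. Inserting these bounds in \eqref{a4}, we conclude
that whenever $\cE\le2\gamma_1h$,
\begin{equation}\label{main}
\begin{aligned}
 \cE\ge\gamma_1h&+4\pi\sum_{n\in\cN}q_n(\chi_1w_n)-\frac{\Lambda T}{2}\\
 &+2\pi\sum_{n\in\cN}\int_J|\cD_n(\chi_2w_n)|^2r\ud r-C\frac{\la^{3/2}}{T}-C_T\la^{7/4}.
\end{aligned}
\end{equation}
The choice $T=1$ already shows that $\epsilon\ge\gamma_1h-Ch^{3/2}$.

To find the sharp coefficient of $h^{3/2}$, we magnify the sheet near a circle. Fix
$r_1\in(r_w,r_0]$, abbreviate $\ell=\ell(r_1)$ and $\tau=\tau(r_1)$, and let
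$\cN_1:=\{n\in\Z:|\la n-r_1|\le\la^{1/8}\}\subset\cN$. Set
\[
 W:=\sum_{n\in\cN_1}w_n(r)e^{in\theta},\qquad
 \Psi(t,y):=\frac{W(r_1+\ell t,\tau y)}{\la\sqrt{m(r_1)}}\quad(t\le0).
\]
The function $\Psi$ has period $Y:=2\pi/\tau$ in $y$. We write $\av{\cdot}$ for the mean over a
period, and we introduce the operators
\[
 D_1:=\partial_t,\qquad D_2:=\partial_y-i(t+r_1/\ell),\qquad D:=(D_1,D_2),\qquad D_+:=D_1+iD_2.
\]
On the $n$th mode, $iD_2$ is multiplication by $(r-\la n)/\ell$. Uniformly for $n\in\cN_1$ and
bounded $t$, we have
\begin{equation}\label{freeze}
 p_n=(1+o(1))\,p_*,\qquad V_n=(1+o(1))\sqrt{p_*}\,\frac{r-\la n}{\ell^2},\qquad
 p_*:=\frac{2ar_0}{r_1}.
\end{equation}
Thus, up to constant factors, $q_n$ corresponds to $|D\Psi|^2$ and $\cD_n$ corresponds to $D_+$.
For any $y_0$, the substitution
\begin{equation}\label{gauge}
 \Psi(t,y_0+y)=e^{i(t+r_1/\ell)y}\,\Psi^0(t,y)
\end{equation}
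preserves the modulus and turns $D$ into the fixed operator $D^0:=(\partial_t+iy,\partial_y)$.

Let $G(y):=\pi^{-1/4}e^{-y^2/2}$. We need the following description of $|\Psi|$, which is proved
in Section~\ref{sec:prop}. Distances are measured in $\R/Y\Z$.

\begin{proposition}\label{prop}
Let $h\to0$ and suppose that $\cE\le\gamma_1h+C_0h^{3/2}$. For each $r_1\in(r_w,r_0]$ there are
finitely many points $y_j\in\R/Y\Z$ and masses $M_j>0$, depending on $h$, such that
$\min_{i\ne j}|y_i-y_j|\to\infty$, $Y^{-1}\sum_jM_j\to1$, and
\[
 \int_{-T}^0\av{\bigl||\Psi|^2-\Gamma\bigr|}\ud t\to0\quad\text{for every $T>0$,}
 \qquad\text{where }\ \Gamma(y):=\sum_jM_jG^2(|y-y_j|).
\]
\end{proposition}

It remains to compute how much a single bundle can gain at the edge.

\begin{lemma}\label{lm3}
There is a universal constant $C$ with the following property. Let $T\ge1$,
$\chi(t):=\cos(\pi t/2T)$ and $S_K:=(-T,0)\times(-K,K)$. Then there exists $K\ge1$ such that
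every $\Psi^0\in H^1(S_K;\mathbb C)$ with $\int_{S_K}\bigl||\Psi^0|^2-G^2(y)\bigr|\le1/K$
satisfies
\[
 \int_{S_K}|D^0(\chi\Psi^0)|^2\ud t\ud y\ge\frac T2-\frac1{2\sqrt2}-\frac CT.
\]
\end{lemma}

\begin{proof}
Suppose that for some $T$ and $C$ there is a counterexample $\Psi^0_K$ for every $K$. The
functions $\chi\Psi^0_K$ are bounded in $H^1$ on each fixed rectangle, so a subsequence converges
weakly as $K\to\infty$. The limit has modulus $\chi G$. An $H^1$ map from a rectangle to the unit
circle has an $H^1$ phase \cite{BZ}, so the limit is $\chi Ge^{i\phi}$ with
$\phi\in H^1_{\mathrm{loc}}((-T,0]\times\R)$. We have $\int G^2=1$,
$\int(G')^2=\int y^2G^2=1/2$, and $\int_{-T}^0\chi^2=T/2$. Lower semicontinuity therefore gives
\begin{equation}\label{contra}
 \mathcal I:=\int_{-T}^0\chi^2\int_\R G^2\bigl[(\partial_t\phi+y)^2+(\partial_y\phi)^2\bigr]
 \ud y\ud t\le\frac T4-\frac1{2\sqrt2}-\frac CT.
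\end{equation}
Let $\beta(t):=\int_\R G^2\partial_y\phi\ud y$. Testing
$\partial_t\partial_y\phi=\partial_y\partial_t\phi$ against cutoffs of $G^2$ shows that
$1+\beta'=2\int_\R yG^2(\partial_t\phi+y)\ud y$. By the Cauchy--Schwarz inequality,
\[
 \mathcal I\ge\int_{-T}^0\chi^2\Bigl[\frac12(1+\beta')^2+\beta^2\Bigr]\ud t.
\]
Put $g(t):=1-e^{\sqrt2t}$. We use $\frac12(1+\beta')^2\ge g(1+\beta')-\frac12g^2$ and integrate
$\chi^2g\beta'$ by parts. The boundary term vanishes at $0$ because $g(0)=0$. It vanishes along a
sequence tending to $-T$ because $\chi\beta\in L^2$ and $\chi(-T)=0$. Minimizing pointwise in
$\beta$, we get
\[
 \mathcal I\ge\int_{-T}^0\chi^2\Bigl(g-\frac{g^2}2\Bigr)-\frac14(\chi g'+2\chi'g)^2\ud t.
\]
Now $g-g^2/2-(g')^2/4=\frac12-e^{2\sqrt2t}$, while $|\chi'|\le\pi/2T$, $0\le g\le1$ and
$\int|g'|\le1$. Hence $\mathcal I\ge T/4-1/(2\sqrt2)-C'/T$ with a universal $C'$. This
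contradicts \eqref{contra} if $C>C'$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm1}]
It suffices to consider a sequence of deformations with $h\to0$ and $\cE\le\gamma_1h$. Take
$r_1=r_0$ and fix $T\ge1$, so that $\chi_1(r)=\chi(t)$. In the first sum of \eqref{main} we
discard the modes outside $\cN_1$. Using \eqref{freeze} and $r_0p_*\la/\ell^2=\omega(r_0)$, we
obtain
\begin{equation}\label{edge}
 4\pi\sum_{n\in\cN}q_n(\chi_1w_n)\ge(1-o(1))\,\Lambda\int_{-T}^0\av{|D(\chi\Psi)|^2}\ud t.
\end{equation}
Take $K$ from Lemma~\ref{lm3} and $y_j,M_j$ from Proposition~\ref{prop}. Since the separation of
the $y_j$ tends to infinity, the intervals $(y_j-K,y_j+K)$ are eventually disjoint, and
\[
 \sum_j\int_{S_K}\bigl||\Psi(t,y_j+y)|^2-M_jG^2(y)\bigr|\ud t\ud y=o(Y).
\]
So the indices whose summand exceeds $M_j/K$ have total mass $o(Y)$. For each of the other
indices we apply Lemma~\ref{lm3} to $M_j^{-1/2}\Psi^0$, with $\Psi^0$ given by \eqref{gauge} for
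$y_0=y_j$. Adding the results,
\[
 \liminf_{h\to0}\int_{-T}^0\av{|D(\chi\Psi)|^2}\ud t\ge\frac T2-\frac1{2\sqrt2}-\frac CT.
\]
With \eqref{main} and \eqref{edge}, this gives
$\liminf(\cE-\gamma_1h)/\Lambda\ge-1/(2\sqrt2)-C/T$. Letting $T\to\infty$ and recalling
\eqref{consts}, we conclude that $\epsilon\ge\gamma_1h-\gamma_2h^{3/2}-o(h^{3/2})$.
\end{proof}

\section{Proof of Proposition~\ref{prop}}\label{sec:prop}

\begin{proof}[Proof of Proposition~\ref{prop}]
For fixed $T$ let $\Omega_T:=\{r_1-T\ell<r<r_1\}$. This annulus has area at most $C_T\la^{1/2}$.

\medskip\noindent\emph{Step 1: bounds on $\Psi$.}
If $n>0$ and $n\notin\cN_1$, then $|1-\kappa_n|\gtrsim\la^{1/8}$ on $\Omega_T$, and so
$\la^{-2}(1+\kappa_n^2)\lesssim\la^{-1/4}V_n^2$ there. For every $n$ we have
$\la^{-2}(1-\kappa_n)^2\lesssim V_n^2$. Hence \eqref{a1} and \eqref{a3} give the following bounds
in $L^2(\Omega_T)$:
\begin{equation}\label{trunc}
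\begin{gathered}
 \Bigl\|\frac{w^+-W}{\la}\Bigr\|_{L^2(\Omega_T)}
 +\Bigl\|\frac{\partial_\theta(w^+-W)}r\Bigr\|_{L^2(\Omega_T)}\lesssim\la^{3/8},\qquad
 \Bigl\|\frac{\partial_\theta W}r-\frac{iW}\la\Bigr\|_{L^2(\Omega_T)}\lesssim\la^{1/2},\\
 \la^{-1}\|W\|_{L^2(\Omega_T)}+\|\nabla w\|_{L^2(\Omega_T)}\le C_T\la^{1/4}.
\end{gathered}
\end{equation}
Since $\partial_\theta w=2\re\partial_\theta w^+$, it follows that
\begin{equation}\label{hoop}
 \int_{\Omega_T}\Bigl|\frac{(\partial_\theta w)^2}{2r^2}-\frac{|W|^2-\re(W^2)}{\la^2}\Bigr|\ud x
 \le C_T\la^{5/8}.
\end{equation}
The function $W^2$ has angular mean zero. Averaging in $\theta$ and using
$\|\rho-m\|_{L^2(J)}\lesssim\la^{1/2}$, we find that
\begin{equation}\label{mass}
 \av{|\Psi|^2}\to1\quad\text{in }L^1(-T,0).
\end{equation}

Next we use \eqref{main} with the cutoffs $\chi_1,\chi_2$ belonging to the value $1$ of the
parameter. It gives
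\begin{equation}\label{slack}
 \sum_{n\in\cN}\Bigl(q_n(\chi_1w_n)+\int_J|\cD_n(\chi_2w_n)|^2\ud r\Bigr)\lesssim\la^{3/2}.
\end{equation}
Let $I\subset(r_w,r_0)$ be an interval of length $\ell$. Let $\eta$ be a cutoff that equals $1$
on $I$, vanishes at distance more than $\ell$ from $I$, and has $|\eta'|\le1/\ell$. By
Lemma~\ref{lm2}, \eqref{slack} and \eqref{a3},
\[
 \sum_{n\in\cN}q_n(\eta\chi_2w_n)\lesssim\sum_{n\in\cN}\Bigl(\int_J|\cD_n(\chi_2w_n)|^2\ud r
 +\frac1\la\int_{J\cap\operatorname{supp}\eta}|w_n|^2\ud r\Bigr)\lesssim\la^{3/2}.
\]
Adding the terms $q_n(\chi_1w_n)$ and using \eqref{IMS}, we get
$\sum_{n\in\cN}\int_I(|w_n'|^2+V_n^2|w_n|^2)\ud r\lesssim\la^{3/2}$. We rescale this bound and
\eqref{slack} by means of \eqref{freeze}, noting that $\chi_2=1$ for $-T<t<-1$ when $h$ is small.
The result is
\begin{equation}\label{Dbounds}
 \limsup_{h\to0}\int_{t_0-1}^{t_0}\av{|D\Psi|^2}\ud t\le C,\qquad
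 \limsup_{h\to0}\int_{-T}^{-1}\av{|D_+\Psi|^2}\ud t\le C,
\end{equation}
with $C$ independent of $t_0\le0$ and $T\ge1$. In the second bound, the errors from
\eqref{freeze} tend to zero because of the first.

By \eqref{mass} and \eqref{Dbounds},
$\av{\bigl||\Psi(t,\cdot)|^2-|\Psi(t',\cdot)|^2\bigr|}\le C_T|t-t'|^{1/2}$ on $[-T,0]$. In
particular, the convergence in \eqref{mass} is uniform.

\medskip\noindent\emph{Step 2: the modulus is asymptotically independent of $t$.}
Call $\zeta(y)$ admissible if it is smooth and $Y$-periodic, with $|\zeta|,|\zeta'|,|\zeta''|\le1$.
Choose an admissible $\zeta$ for each $h$, and set $f_h(t):=\av{\zeta|\Psi(t,\cdot)|^2}$.

Given $\eta\in C_c^\infty(-T,0)$, regard $\Theta:=\ell^2\eta(t)\zeta(y)$ as a function on
$\Omega$. The field $\cof\nabla^2\Theta$ is symmetric, divergence free and compactly supported in
$\Omega_T$, so it is orthogonal to $e(v)$. It is bounded uniformly in $h$, because $\ell$ and
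$\tau$ are comparable, and its $\theta\theta$ component is $\eta''\zeta$. Testing \eqref{Z}
against this field, and allowing constants to depend on $\eta$, we obtain
\[
 \Bigl|\int_{\Omega_T}\eta''\zeta\Bigl(\frac{(\partial_\theta w)^2}{2r^2}-m\Bigr)\ud x\Bigr|
 \le C_T\int_{\Omega_T}|Z|+|\partial_rw||\nabla w|+|w|\ud x\le C_T\la^{3/4}
\]
by \eqref{a1} and \eqref{trunc}. The term containing $m$ is $O(\la)$, since $\int\eta''=0$ and
$rm$ is Lipschitz. In the other term we use \eqref{hoop}. The contribution of $W^2$ is small:
writing
\[
 \frac{W^2}{\la^2}=\frac{\partial_\theta(W^2)}{2i\la r}
 +\frac{iW}{\la}\Bigl(\frac{\partial_\theta W}r-\frac{iW}\la\Bigr)
\]
and integrating the first term by parts, we see from \eqref{trunc} that it is $O(\la^{3/4})$.
Thus $\la^{-2}\int_{\Omega_T}\eta''\zeta|W|^2\ud x=O(\la^{5/8})=o(\ell)$, which means that
$\int\eta''f_h\ud t\to0$.

By Step 1, every subsequence of $f_h$ has a further subsequence converging locally uniformly on
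$(-\infty,0]$, and the limit satisfies $|f|\le1$. We have just shown that $f$ is affine. Being
bounded on a half-line, it is constant. Since the choice of $\zeta$ was arbitrary, we have for all
$t,t'\le0$
\begin{equation}\label{weak}
 \sup_{\zeta\text{ admissible}}
 \bigl|\av{\zeta\,(|\Psi(t,\cdot)|^2-|\Psi(t',\cdot)|^2)}\bigr|\to0.
\end{equation}
Mollification at a scale $\varepsilon\in(0,1)$ shows that every periodic $g$ satisfies
\[
 \av{|g|}\le\varepsilon\av{|\partial_yg|}+C\varepsilon^{-2}\sup_{\zeta\text{ admissible}}|\av{\zeta g}|.
\]
We apply this to $g=|\Psi(t,\cdot)|^2-\varrho$, where $\varrho(y):=\int_{-1}^0|\Psi|^2\ud t$, and
integrate in $t$. The first term is at most $C_T\varepsilon$, because
$\bigl|\partial_y|\Psi|^2\bigr|\le2|\Psi||D_2\Psi|$. The second tends to zero by \eqref{weak} and
bounded convergence. Therefore
\begin{equation}\label{strong}
 \int_{-T}^0\av{\bigl||\Psi|^2-\varrho\bigr|}\ud t\to0\quad\text{for every }T.
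\end{equation}

\medskip\noindent\emph{Step 3: the profile $\varrho$ is a sum of Gaussians.}
For each integer $T\ge2$ and all small $h$, \eqref{Dbounds} provides a unit interval in $(-T,-1)$
on which the integral of $\av{|D_+\Psi|^2}$ is at most $C/T$. Letting $T$ grow slowly as $h\to0$,
we obtain unit intervals $U=U_h$ and positive numbers $\varepsilon_h\to0$ with
\[
 \int_U\av{|D\Psi|^2}\ud t\le C,\qquad
 \int_U\av{|D_+\Psi|^2+\bigl||\Psi|^2-\varrho\bigr|}\ud t\le\varepsilon_h^2.
\]

Fix $K\ge16$, and place $\lfloor Y/K\rfloor$ consecutive intervals of length $K$ on $\R/Y\Z$. The
\emph{core} of such an interval consists of its points at distance at least $\sqrt K$ from its
ends. By averaging over translations, we can arrange that the integral of $\varrho$ outside the
cores is at most $3K^{-1/2}Y$. Let $\mu_I:=\int_I\varrho$. Call an interval $I$ of the family
\emph{good} if $\mu_I>0$, its core carries at least $\frac34\mu_I$, and
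\[
 \int_{U\times I}|D\Psi|^2\le K\mu_I,\qquad
 \int_{U\times I}|D_+\Psi|^2+\bigl||\Psi|^2-\varrho\bigr|\le\varepsilon_h\mu_I.
\]
The integral of $\varrho$ outside the good intervals is then at most
$C(K^{-1/2}+\varepsilon_h)Y$.

Consider any sequence of good intervals, with $h\to0$. Apply \eqref{gauge} at the midpoint of
$I$, translate $U$ to $(0,1)$, and divide by $\mu_I^{1/2}$. The resulting functions are bounded in
$H^1((0,1)\times(-K/2,K/2))$. A subsequence converges weakly in $H^1$ and strongly in $L^2$ to a
function $\Psi_\infty$ of unit $L^2$ norm. Its modulus is independent of $t$, the translates of
$\varrho/\mu_I$ converge to $|\Psi_\infty|^2$ in $L^1$, and
\[
 (\partial_t+i\partial_y+iy)\Psi_\infty=0.
\]
Thus $\Psi_\infty=e^{-y^2/2}F(t+iy)$ with $F$ holomorphic. The zeros of $F$ are isolated and
$|F|$ does not depend on $t$, so $F$ has no zeros. Then $\log|F|$ is a harmonic function of $y$
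alone, and hence affine. We conclude that $|\Psi_\infty|^2=c\,G^2(y-y_*)$ for some $c>0$ and
$y_*\in\R$.

The center $y_*$ lies in the core. Suppose, for instance, that it lies beyond the right end $b$
of the core. By reflection, the mass of $|\Psi_\infty|^2$ in $(b-\sqrt K,b)$ is at most its mass
in $(b,b+\sqrt K)$, which is at most $1/4$. Each further shift by $\sqrt K$ to the left reduces
the mass by a factor of at least $e^{K}$. So the core carries at most $1/2$, a contradiction. It
follows that $c\le2$, and that the Gaussian has mass at most $Ce^{-K}$ outside $(-K/2,K/2)$.

The sequence of good intervals was arbitrary. Hence, for each good interval $I_j$, there are $y_j$
in its core and $0<M_j\le2\mu_{I_j}$ such that
$\int_{I_j}|\varrho-M_jG^2(y-y_j)|\ud y=o(\mu_{I_j})$, uniformly in $j$. The points $y_j$ are at
least $2\sqrt K$ apart, and the corresponding function $\Gamma$ satisfies
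\[
 \limsup_{h\to0}\av{|\varrho-\Gamma|}\le CK^{-1/2}.
\]
We now let $K$ grow slowly as $h\to0$. In view of \eqref{strong} and \eqref{mass}, this proves
the proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
The upper bound in Theorem~\ref{thm1}, proved independently in Section~\ref{sec:ub}, shows that
Proposition~\ref{prop} applies. Part (i) is that proposition in the original variables, with $W$
replaced by $w^+$ by means of \eqref{trunc}.

For part (ii), \eqref{a1} and \eqref{a2} show that $\partial_rw\to0$ in $L^2(\Omega)$, that
$\nabla w\to0$ in $L^2(\{r<r_w\})$, and that $\|\nabla w\|^2\to2\int_\Omega m\ud x$. Fix
$r_1\in(r_w,r_0]$. The number of points $y_j$ is $o(Y)$, so the Cauchy--Schwarz inequality gives
$\av{\Gamma^{1/2}}\lesssim Y^{-1}\sum_jM_j^{1/2}\to0$. Hence $\int_{-T}^0\av{|\Psi|}\ud t\to0$,
and by \eqref{trunc},
\[
 h^{-1/2}\int_{r_1-\sqrt h}^{r_1}\int_0^{2\pi}|\partial_\theta w|\ud\theta\ud r\to0.
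\]
By \eqref{a3}, the left side is bounded uniformly in $r_1$ and $h$. Integrating in $r_1$ and using
bounded convergence, we find that $\partial_\theta w\to0$ in $L^1(\{r_w<r<r_0-\sqrt h\})$. The
remaining annulus has vanishing area, so $\nabla w\to0$ in $L^1(\Omega)$. The assertions for the
other exponents follow by H\"older interpolation with the $L^2$ norm.
\end{proof}

\section{The upper bound}\label{sec:ub}

By \eqref{split}, we need a function $w$ for which $Q(w)$ matches the lower bound, and a field
$v$ for which $\|Z\|^2=o(h^{3/2})$. We motivate the construction in two passes, and then give the
proof.

\medskip\noindent{\sc First pass.}
Theorem~\ref{thm2} suggests bundles proportional to
$\la\sqrt m\,e^{-\theta^2/2\tau^2}\sin(r\theta/\la)$, repeated with an angular period $2\delta$
slightly larger than $\tau$. (By Poisson summation, the constructions of \cite{BK,BR} are also
essentially periodic arrays of wave packets. We work in physical space and optimize the packet.)
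The wrinkles in a bundle are nearly parallel, and they have the preferred wavelength at every
radius. They store length very unevenly in $\theta$, but this unevenness varies slowly in $r$, so
it can be absorbed by in-plane displacements. This gives the term $\gamma_1h$. However, it misses
the gain at $r_0$, and ending the bundles at $r_w$ costs about $\delta^3\gg h^{3/2}$.

\medskip\noindent{\sc Second pass.}
Near $r_w$ we spread each bundle over almost its whole sector before ending it. This is cheap,
because $m$ is small there. Near $r_0$ we replace the phase $r\theta$ by $k(r)r\theta$, with $k$
close to $1$, so as to turn the wrinkles toward the radial direction. On its own this would create
too much shear. The unwanted shear cancels if we also replace $\theta$ by $k^2\theta$ in the
amplitude.

\medskip
We turn to the proof. Fix a real function $\psi\in C_c^\infty((-\infty,0])$, which need not vanish
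at $0$; constants may now depend on $\psi$. Let $L:=\log(1/\la)$. We write $X\preceq X'$, or
$X=O^*(X')$, if $|X|\le CL^CX'$. Set
\[
 N:=\Bigl\lfloor\frac{1}{L\sqrt\la}\Bigr\rfloor,\qquad\delta:=\frac\pi N,\qquad
 d_0:=\frac{\sqrt\la}L,\qquad d_1:=\la^{1/3},\qquad s:=r-r_w,
\]
so that $\delta$ is comparable to $L\sqrt\la$. We define $w$ and $v$ on the sector
$|\theta|\le\delta$ and extend them periodically in $\theta$ (for $v$, in polar components). Both
will vanish for $s\le d_0$. In this section $\fint$ denotes the average over $(-\delta,\delta)$.

\medskip\noindent\emph{The out-of-plane displacement.}
Let $\eta:\R\to[0,1]$ be smooth, with $\eta=0$ on $(-\infty,1]$ and $\eta=1$ on $[2,\infty)$.
Define a flat profile and a Gaussian profile by
\[
 \Pi_0(\vartheta):=c_0\,\eta\bigl(L^3(1-|\vartheta|/\delta)\bigr),\qquad
 \Pi_1(r,\vartheta):=c_1(r)\,\eta(4-6|\vartheta|/\delta)\,e^{-\vartheta^2/2\tau(r)^2},
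\]
where $c_0,c_1(r)>0$ are chosen so that $\fint\Pi_0^2=\fint\Pi_1^2=1$. Then
$\fint|\Pi_0^2-1|\lesssim L^{-3}$, and $\Pi_1$ is supported in $|\vartheta|\le\delta/2$. With
$z:=\eta(s/d_1)$, let
\[
 \Pi:=\frac{(1-z)\Pi_0+z\Pi_1}{\bigl(\fint((1-z)\Pi_0+z\Pi_1)^2\bigr)^{1/2}},\qquad
 \mu(r):=\eta(s/d_0)^2\,m(r).
\]
The denominator is at least $2^{-1/2}$, since both profiles are nonnegative. With
$\ell:=\ell(r_0)$, define
\[
 \varphi(r):=r+\ell\,\psi\Bigl(\frac{r-r_0}{\ell}\Bigr),\qquad k(r):=\frac{\varphi(r)}r.
\]
Then $|k-1|\lesssim\la^{1/2}$, $|k'|\lesssim1$ and $|k''|\lesssim\la^{-1/2}$. Moreover $k=1$
outside an interval of length $O(\la^{1/2})$ adjacent to $r_0$, which we call the \emph{edge
layer}. Finally, let
\[
 A(r,\theta):=\sqrt{\mu(r)}\,\Pi(r,k^2\theta),\qquad\Phi(r,\theta):=\varphi(r)\theta,\qquad
 w:=2\la A\sin(\Phi/\la).
\]
In the edge layer $\Pi=\Pi_1$. So $A$ vanishes near the sides of the sector, and $w$ is smooth on
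$\overline\Omega$. Since $w$ is odd in $\theta$, its angular mean is zero and
$\cL(w)=O(\la^2)$.

For $i\le2$ and $j\le4$, differentiation gives
$\partial_r^i\partial_\vartheta^j\Pi\preceq s^{-i}\la^{-j/2}$ and
$|(\sqrt\mu)^{(i)}|\lesssim s^{1/2-i}$. Since $\theta\preceq\la^{1/2}$, and $s\ge d_0$ on the
support of $A$, it follows that
\begin{equation}\label{Abounds}
 \partial_r^i\partial_\theta^jA\preceq s^{1/2-i}\la^{-j/2}\quad(i\le1,\ i+j\le4),\qquad
 \partial_{rr}A\preceq\la^{-3/4}.
\end{equation}
In particular $\nabla^jA\preceq\la^{-j/2}$ for $j\le2$. We also have
$\nabla\Phi=\varphi'\theta\,e_r+k\,e_\theta$. The $rr$, $r\theta$ and $\theta\theta$ components of
$\nabla^2\Phi$ are $\varphi''\theta$, $k'$ and $\varphi'\theta/r$, so $\nabla^2\Phi\preceq1$.

\medskip\noindent\emph{The in-plane displacement.}
We take $v:=v^1+v^2$. The first field removes the fast oscillations from the strain, in the manner
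of the correctors used in convex integration (see e.g.\ \cite{LP}):
\[
 v^1:=-\frac\la2A^2\nabla\Phi\,\sin\frac{2\Phi}\la+\frac{\la^2}2A\nabla A\,\cos\frac{2\Phi}\la.
\]
Indeed, a direct computation gives
\begin{multline}\label{fast}
 e(v^1)+\frac12\nabla w\otimes\nabla w-A^2\nabla\Phi\otimes\nabla\Phi\\
 =-\frac\la2A^2\nabla^2\Phi\,\sin\frac{2\Phi}\la+\frac{\la^2}4\nabla^2(A^2)\cos\frac{2\Phi}\la
 +2\la^2\nabla A\otimes\nabla A\,\sin^2\frac\Phi\la=O^*(\la).
\end{multline}
To define $v^2$, let $B(r,\vartheta):=\mu(r)\int_0^\vartheta\Pi(r,\vartheta')^2\ud\vartheta'$ and
\[
 S(r,\theta):=2k^2A^2\theta-r\bigl[(\partial_rB)(r,k^2\theta)-\mu'\theta\bigr],
\]
and set
\[
 v^2_\theta:=-r\bigl[B(r,k^2\theta)-\mu\theta\bigr],\qquad
 v^2_r:=-r\int_{-\delta}^\theta S(r,\theta')\ud\theta'.
\]
Both components vanish at $\theta=\pm\delta$, because $B(r,\pm k^2\delta)=\pm\mu\delta$ and $S$ is
odd in $\theta$. So the periodic extension of $v^2$ is Lipschitz. Using $\varphi'=k+rk'$, we find
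\[
 \frac{\partial_\theta v^2_\theta}r+k^2A^2=\mu,\qquad
 r\partial_r\Bigl(\frac{v^2_\theta}r\Bigr)+2A^2k\varphi'\theta=S=-\frac{\partial_\theta v^2_r}r.
\]
The terms containing $k'$ have cancelled in the second identity. The tensor
$Z':=e(v^2)+A^2\nabla\Phi\otimes\nabla\Phi-m\,e_\theta\otimes e_\theta$ therefore has the
components
\[
 Z'_{rr}=\partial_rv^2_r+(A\varphi'\theta)^2,\qquad Z'_{r\theta}=0,\qquad
 Z'_{\theta\theta}=\frac{v^2_r}r+\mu-m.
\]
The bounds on $\Pi$, $\mu$ and $k'$ give $S\preceq\la^{1/2}$ and $\partial_rS\preceq\la^{1/2}/s$.
Hence $v^2_r\preceq\la$ and $\partial_rv^2_r\preceq\la/s$. For $d_0\le s\le d_1$ we need a sharper
bound. There $k=1$ and $\Pi=\Pi_0$, so
\[
 S=2\mu\Pi_0^2\theta-r\mu'\int_0^\theta(\Pi_0^2-1)\ud\vartheta,\qquad\text{and thus}\qquad
 |\partial_rv^2_r|\lesssim\delta^2\Bigl(1+\frac1{L^3s}\Bigr).
\]
Also $\|\mu-m\|^2\lesssim d_0^3$. By \eqref{Z} and \eqref{fast} we have $Z=Z'+O^*(\la)$, and so
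\begin{equation}\label{Zsmall}
 \|Z\|^2\lesssim d_0^3+\frac{\delta^4}{L^6d_0}+O^*\Bigl(\frac{\la^2}{d_1}\Bigr)
 \lesssim\frac{\la^{3/2}}L.
\end{equation}

\medskip\noindent\emph{The quadratic term.}
By \eqref{QP} we have $Q(w)\le P(w)$. The last term of $P(w)$ vanishes, since $w$ is supported in
$\{r\ge r_w\}$. The bounds above give $\la H_{rr}\preceq\la$. The quantities $\partial_rw$,
$\la H_{r\theta}$ and $\la H_{\theta\theta}+w/\la$ equal $2\im(X_ie^{i\Phi/\la})$ for $i=1,2,3$
respectively, where
\begin{align*}
 X_1&=\la\partial_rA+iA\varphi'\theta,\\
 X_2&=-Ak\varphi'\theta+\la^2(\nabla^2A)_{r\theta}
 +i\la\Bigl(k\partial_rA+\varphi'\theta\frac{\partial_\theta A}r+k'A\Bigr),\\
 X_3&=A(1-k^2)+\la^2(\nabla^2A)_{\theta\theta}
 +i\la\Bigl(2k\frac{\partial_\theta A}r+\frac{A\varphi'\theta}r\Bigr).
\end{align*}
By \eqref{Abounds}, $\partial_\theta^jX_i\preceq\la^{(1-j)/2}$ for $j\le2$. Integrating by parts
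twice in $\theta$ in the oscillatory term, we get
\[
 \fint\bigl(2\im(X_ie^{i\Phi/\la})\bigr)^2\ud\theta=2\fint|X_i|^2\ud\theta+O^*(\la^2).
\]
We square the real and imaginary parts separately and use \eqref{Abounds} again. This shows that
$|X_1|^2$ and $|X_2|^2$ equal $(A\varphi'\theta)^2$, and that $|X_3|^2$ equals
$4(k-1)^2A^2+4\la^2(\partial_\theta A)^2/r^2$, up to errors that are $O^*(\la^2/s)$ outside the
edge layer and $O^*(\la^{3/2})$ inside it. These errors integrate to $O^*(\la^2)$ over
$\{s\ge d_0\}$. Since $\sigma_r+2a=2ar_0/r$, we obtain
\begin{equation}\label{Qup}
 Q(w)\le4\pi\int_{r_w}^{r_0}\fint\Bigl[2ar_0(A\varphi'\theta)^2
 +\frac{4a\la^2}{r}(\partial_\theta A)^2+4ar(k-1)^2A^2\Bigr]\ud\theta\ud r+O^*(\la^2).
\end{equation}

For $s\le2d_1$ the integrand is $O^*(\la s)$, so this region contributes $O^*(\la^{5/3})$. For
$s\ge2d_1$ we have $\mu=m$ and $\Pi=\Pi_1$. The cutoff in $\Pi_1$ acts only where the Gaussian is
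smaller than $e^{-cL^2}$. Hence, up to errors smaller than any power of $\la$,
\[
 \fint A^2\ud\theta=\frac m{k^2},\qquad\fint\theta^2A^2\ud\theta=\frac{m\tau^2}{2k^6},\qquad
 \fint(\partial_\theta A)^2\ud\theta=\frac{mk^2}{2\tau^2}.
\]
Replacing $k$ by $1$ in these three expressions changes \eqref{Qup} by $O(\la^2)$. By
\eqref{scales},
\[
 ar_0\tau^2=\frac{2a\la^2}{r\tau^2}=\frac{\la\omega}2,\qquad
 4ar(k-1)^2=\bigl(1+O(\la^{1/2})\bigr)\la\omega\psi^2,
\]
where $\psi$ is evaluated at $t=(r-r_0)/\ell$. Since $\varphi'=1+\psi'$, it follows from
\eqref{consts} that
\begin{align*}
 Q(w)&\le4\pi\la\int_{r_w}^{r_0}\omega m\Bigl[1+\psi'+\frac12(\psi')^2+\psi^2\Bigr]\ud r
 +O^*(\la^{5/3})\\
 &=\gamma_1h+\Lambda\Bigl(\psi(0)+\int_{-\infty}^0\frac12(\psi')^2+\psi^2\ud t\Bigr)+O^*(\la^{5/3}).
\end{align*}

Combining this with \eqref{split} and \eqref{Zsmall}, we conclude that
\[
 \limsup_{h\to0}\frac{\epsilon-\gamma_1h}{\Lambda}
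 \le\psi(0)+\int_{-\infty}^0\frac12(\psi')^2+\psi^2\ud t.
\]
The right side is continuous on $H^1(-\infty,0)$, so by density we may take
$\psi(t)=-e^{\sqrt2t}/\sqrt2$. This gives the value $-1/(2\sqrt2)$. Hence
$\epsilon\le\gamma_1h-\gamma_2h^{3/2}+o(h^{3/2})$, and the proof of Theorem~\ref{thm1} is
complete. \qed

\medskip
For the optimal $\psi$ we have $\varphi'(r_0)=0$. Thus the wrinkles of a bundle, which are nearly
parallel in the interior, fan out in the edge layer and meet the boundary at right angles.

\begin{remark}\label{rem}
The polar form of the energy used in \cite{BK,BR} amounts to taking
$H_{r\theta}=\partial_{r\theta}w/r$ and $H_{\theta\theta}=\partial_{\theta\theta}w/r^2$.
Theorem~\ref{thm1} holds for that functional with the same constants. In this case $Q=P$ exactly,
and in $\cL$ the Laplacian is replaced by $\partial_{rr}$ and the constant term is halved. The
terms $\sqrt a\,\la w_n'/r$ and $w_n/r$ disappear from \eqref{Pmodes}. So Lemma~\ref{lm1} holds
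with no boundary or cross terms to estimate, and the rest of the lower bound is unchanged. In the
upper bound, the real parts of $X_2$ and $X_3$ change by $O^*(\la^{3/2})$, and their imaginary
parts by $O^*(\la)$ and $O^*(\la^{3/2})$ respectively. These changes are within the errors allowed
in \eqref{Qup}.
\end{remark}

\end{document}
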